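\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[a4paper,width=150mm,top=25mm,bottom=25mm,centering]{geometry}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}

\begin{document}

\title[Exotic 4-manifolds with $b_2=1$ and lens space boundary]{On exotic 4-manifolds with $\boldsymbol{b_2=1}$ and lens space boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the lens space $L(139,84)$ bounds two compact, simply-connected, smooth 4-manifolds with second Betti number one that are homeomorphic but not diffeomorphic. They are distinguished by the minimal genus of a generator of the second homology, and they remain distinct after connected sum with homotopy 4-spheres. We deduce that the 5-sphere carries smooth pseudofree circle actions that are topologically, but not smoothly, conjugate. The 4-manifolds come from two rational homology projective planes with the same singularity, one with ample and one with anti-ample canonical divisor.
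\end{abstract}

\maketitle

\section{Introduction}
Throughout, homology has integer coefficients, algebraic surfaces are complex, and $L(p,q)$, for $p>q>0$, is oriented as the link of the cyclic quotient singularity of type $(p,q)$. Two smooth manifolds form an \emph{exotic pair} if they are homeomorphic but not diffeomorphic. A central problem in 4-dimensional topology is to find out how small such a pair can be.

The standard test case is $\CP^2$. After a ball is removed, a homotopy $\CP^2$ becomes a simply-connected 4-manifold with $b_2=1$ bounded by $S^3$. Replacing $S^3$ by a cyclic quotient, which amounts to allowing one orbifold point, gives the following form of the problem.

\begin{question}\label{q:filling}
Does some lens space bound an exotic pair of compact, simply-connected, smooth $4$-manifolds with definite intersection form? Can they have $b_2=1$?
\end{question}

The value $b_2=1$ is the smallest possible, since the boundary of a simply-connected 4-manifold with $b_2=0$ is a homology sphere, if it is connected. Examples are known once any one of the conditions is dropped. Akbulut \cite{Akb91} found an exotic simply-connected pair with $b_2=1$, whose boundary is not spherical. Gompf's nuclei \cite{Gom91} give exotic pairs bounded by the Poincar\'e sphere, but they are indefinite with $b_2=2$. Etnyre, Min and Mukherjee \cite{EMM22} constructed exotic simply-connected fillings of many 3-manifolds, including lens spaces, with large $b_2$. Closed exotic definite 4-manifolds were found by Levine, Lidman and Piccirillo \cite{LLP23}, and with $b_2=1$ by Stipsicz and Szab\'o \cite{SS24}; these have fundamental group $\Z_2$.

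Question \ref{q:filling} has a counterpart in dimension five. A smooth circle action is \emph{pseudofree} if it is free away from finitely many \emph{exceptional orbits}, which have finite isotropy. Such actions on $S^5$ correspond to simply-connected 4-manifolds with $b_2=1$ whose boundary components are lens spaces \cite{FS85,Kol08}. The Montgomery--Yang problem asks how many exceptional orbits there can be, and its algebraic version was recently settled in \cite{JPP26}. Here we ask instead whether the topology of an action determines it smoothly.

\begin{question}\label{q:action}
If two smooth pseudofree circle actions on $S^5$ are conjugate by a homeomorphism, are they conjugate by a diffeomorphism?
\end{question}

For free actions, this is again the problem of an exotic $\CP^2$. We know of no unconditional answer to either question in the literature. Exotic 4-spheres were announced very recently in \cite{OAI26}. Assuming calculations announced there, Akhmedov and Park \cite{AP26} obtain exotic copies of $\#k\CP^2$ by connected sum with these spheres. Our arguments are independent of that work, and the difference between our manifolds cannot be accounted for by homotopy spheres.

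The aim of this article is to answer Questions \ref{q:filling} and \ref{q:action}. We use an idea of Jo, Park and Park \cite{JPP24}: contract a chain of rational curves to obtain a rational homology projective plane, and delete a neighborhood of the singular point. They used it to study which lens spaces bound a 4-manifold with $b_2=1$. We apply it twice to the same lens space. The singularity determines the square of the canonical divisor but not its sign, and we realize both signs. Boyer's classification does not see the sign, whereas the adjunction inequality does.

\begin{theorem}\label{thm:filling}
The lens space $L(139,84)$ bounds compact, oriented, simply-connected, smooth $4$-manifolds $W^+$ and $W^-$ with $b_2=b_2^+=1$ that have the following properties.
\begin{enumerate}
\item The identity of $L(139,84)$ extends to a homeomorphism $W^+\to W^-$.
\item A generator of $H_2(W^-)$ is represented by a smoothly embedded surface of genus $69$.
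\item For every smooth homotopy $4$-sphere $Z$, a smoothly embedded connected surface representing a generator of $H_2(W^+\#Z)$ has genus at least $72$.
\end{enumerate}
In particular, $W^+$ and $W^-$ form an exotic pair, and so do $W^+\#Z$ and $W^-\#Z'$ for any homotopy $4$-spheres $Z$ and $Z'$.
\end{theorem}

The same construction gives a second pair, bounded by $L(79,48)\sqcup L(5,1)$. Together they give a negative answer to Question \ref{q:action}.

\begin{theorem}\label{thm:action}
There are two smooth pseudofree circle actions on the standard $S^5$, each with a single exceptional orbit and isotropy $\Z_{139}$, that are conjugate by a homeomorphism but not by a diffeomorphism. There is also such a pair with two exceptional orbits and isotropy groups $\Z_5$ and $\Z_{79}$.
\end{theorem}

\begin{remark}
We do not claim that either algebraic surface behind Theorem \ref{thm:filling} is new; see Section \ref{sec:discussion} for the work of Hwang--Keum and Kojima. The new point is that they have the same singularity and homeomorphic smooth loci. The closed prototypes, in which the sign of the canonical class separates homeomorphic surfaces, are due to Donaldson \cite{Don87} and Kotschick \cite{Kot89}. Our result does not produce an exotic closed $\CP^2$.
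\end{remark}

\section{Preliminaries}\label{sec:prelim}
This section collects the tools for comparing two fillings, topologically and smoothly, and then describes the source of our fillings. We write $[b_1,\dots,b_m]$ for the continued fraction $b_1-1/(b_2-1/(\cdots-1/b_m))$, and $[2]^k$ for $k$ consecutive entries equal to $2$.

\subsection{Boyer's Classification}
We need the following case of Boyer's theorem. The other obstructions in the general statement vanish here, because the manifolds are smooth and $H^1(M;\Z_2)=0$.

\begin{theorem}[{\cite{Boy86}}]\label{thm:boyer}
Let $V_1$ and $V_2$ be compact, oriented, simply-connected, smooth $4$-manifolds with the same connected oriented boundary $M$, where $H_1(M)$ has odd order. Suppose there is an isometry $H_2(V_1)\to H_2(V_2)$ whose adjoint $H_2(V_2,M)\to H_2(V_1,M)$ commutes with the boundary maps to $H_1(M)$. Then the identity of $M$ extends to a homeomorphism $V_1\to V_2$.
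\end{theorem}

\begin{corollary}\label{cor:homeo}
Let $W_1$ and $W_2$ be compact, oriented, simply-connected, smooth $4$-manifolds with $b_2=b_2^+=1$. Suppose they have the same oriented boundary, a nonempty disjoint union of lens spaces whose orders are distinct odd primes. Then there is a homeomorphism $W_1\to W_2$ that restricts to a diffeomorphism of the boundary. If the boundary is connected, this restriction can be taken to be the identity.
\end{corollary}

\begin{proof}
Let $\delta$ be the product of the orders. The exact sequence
\[
H_2(W_i)\to H_2(W_i,\partial W_i)\to H_1(\partial W_i)\to 0
\]
shows that the intersection form of $W_i$ is $(\delta)$. It also shows that a generator of $H_2(W_i,\partial W_i)$ maps to a generator $x_i$ of $H_1(\partial W_i)\cong\Z_\delta$. Both $x_1$ and $x_2$ have self-linking $-1/\delta$. Hence $x_2=cx_1$ with $c^2\equiv 1\pmod\delta$, so $c\equiv\pm1$ modulo each prime factor of $\delta$.

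If the boundary is connected, then $x_2=\pm x_1$. One of the two isometries $H_2(W_1)\to H_2(W_2)$ then satisfies the hypothesis of Theorem \ref{thm:boyer}.

In general, complex conjugation is an orientation-preserving diffeomorphism of a lens space acting by $-1$ on $H_1$. Using it to change the identification of some boundary components, we arrange $x_2=x_1$. Join the boundary components of each $W_i$ by a minimal collection of disjoint arcs, and extend the identification over neighborhoods of the arcs. Deleting these neighborhoods changes neither $\pi_1$ nor the intersection form, and it makes the boundary the connected sum of the lens spaces. Now apply Theorem \ref{thm:boyer} and put the neighborhoods back.
\end{proof}

\subsection{The Adjunction Inequality}
The smooth obstruction is the following form of the Thom conjecture.

\begin{theorem}[{\cite{KM94,MST96,OS00}}]\label{thm:adjunction}
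Let $X$ be a smooth projective surface with $b_1=0$ and $b_2^+=1$, and let $Z$ be a smooth homotopy $4$-sphere. Let $H$ be a nef divisor class with $H^2>0$ and $K_X\cdot H>0$. If a connected, oriented, smoothly embedded surface of genus $g$ in $X\#Z$ represents $H$, then
\[
2g-2\geq H^2+K_X\cdot H.
\]
\end{theorem}

The theorem is usually stated for $Z=S^4$, so we indicate why $Z$ is harmless. Consider the spin$^c$ structure with $c_1=-K_X$. Since $H$ lies in the same component of the positive cone as a K\"ahler class and $c_1\cdot H<0$, the Seiberg--Witten chamber determined by $H$ is the one in which the invariant is $\pm1$ \cite{Tau94}. The adjunction inequality for $b_2^+=1$ in \cite{OS00} requires only this nonvanishing. Connected sum with $Z$ does not change the invariant, by the gluing argument of \cite{KMT95}, which applies in each chamber.

To produce a surface of small genus, we use a theorem of Harbourne.

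\begin{theorem}[{\cite[Theorem III.1]{Har97}}]\label{thm:harbourne}
Let $X$ be a smooth projective rational surface with an effective anticanonical divisor. If $H$ is a nef divisor with $-K_X\cdot H\geq 2$, then $|H|$ has no base points.
\end{theorem}

\subsection{Rational Homology Projective Planes with Cyclic Singularities}\label{subsec:planes}
Let $X$ be a smooth projective rational surface. Let $D\subset X$ be a disjoint union of linear chains of smooth rational curves of self-intersection at most $-2$, with $b_2(X)-1$ components in total. By \cite{Art62}, there is a contraction $\pi\colon X\to S$ of $D$ onto a normal projective surface of Picard number one. Such a surface has the Betti numbers of $\CP^2$ and is called a \emph{$\Q$-homology $\CP^2$}. A chain with self-intersections $-b_1,\dots,-b_m$ becomes a cyclic singularity of type $(p,q)$, where $p/q=[b_1,\dots,b_m]$.

Following \cite{JPP24}, let $W$ be the complement in $X$ of an open regular neighborhood of $D$. Its interior is diffeomorphic to the smooth locus $S^0=X\setminus D$. Each singularity of type $(p,q)$ contributes a component $L(p,p-q)$ to $\partial W$. Let $\delta$ be the product of the orders $p$.

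\begin{lemma}\label{lem:homology}
If $\delta$ is squarefree, then $H_1(W)=0$ and $H_2(W)\cong\Z$. The image of $H_2(W)$ in $H_2(X)$ is generated by a nef divisor class $H$ with $H^2=\delta$, and
\[
(K_X\cdot H)^2=\delta\, K_S^2 .
\]
Moreover, $K_X\cdot H$ is positive if $K_S$ is ample and negative if $-K_S$ is ample.
\end{lemma}

\begin{proof}
Let $\Lambda\subset H_2(X)$ be spanned by the components of $D$. Its determinant has absolute value $\delta$. The square of the index of $\Lambda$ in its primitive closure divides $\delta$, so $\Lambda$ is primitive. As $H_2(X)$ is unimodular, the map $H_2(X)\to\Lambda^*=H^2(D)$ is onto. By duality, the sequence of the pair $(X,W)$ reads
\[
0=H^1(D)\to H_2(W)\to H_2(X)\to H^2(D)\to H_1(W)\to 0.
\]
Thus $H_1(W)=0$ and $H_2(W)=\Lambda^\perp$. This lattice has rank one and determinant of absolute value $\delta$, and it contains the pullback of an ample divisor on $S$. Let $H$ be the generator that is a positive multiple of this pullback. Then $H$ is nef and $H^2=\delta$.

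Finally, $\pi^*K_S\equiv cH$ for some $c\in\Q$, and $\pi^*K_S-K_X$ is supported on $D$. Hence $K_X\cdot H=c\delta$ and $K_S^2=c^2\delta$, which gives the remaining claims.
\end{proof}

\section{Two Planes with the Same Singularities}\label{sec:construction}
In this section, we construct the two pairs of surfaces at once. Let $(n,d)$ be either $(9,1)$ or $(5,5)$, and put
\[
p:=15n+4\quad\text{and}\quad q:=6n+1,\qquad\text{so that}\qquad \frac pq=\left[3,3,[2]^{n-2},3,2\right].
\]
Thus $(p,q)$ is $(139,55)$ or $(79,31)$. In both cases $p$ is prime and $pd$ is squarefree.

By \cite{Bea82}, there is a rational elliptic surface $\varphi\colon R\to\CP^1$ with a section $\sigma$ whose singular fibers have types $I_n,I_d,I_1,I_1$. Write the first fiber as a cycle $\Theta=\Theta_0+\cdots+\Theta_{n-1}$, where $\Theta_0$ meets $\sigma$. Let $A$ be the chain formed by the $d-1$ components of the second fiber that miss $\sigma$; it is empty when $d=1$. Call the last two fibers $C$ and $C'$.

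Contract the $(-1)$-curve $\sigma$, and call the resulting surface $Y$. We keep the same names for images and proper transforms of curves. We have $b_2(Y)=9$ and $K_Y^2=1$, and $\Theta$ is an anticanonical divisor on $Y$. On $Y$,
\[
\Theta_0^2=-1,\qquad \Theta_1^2=\cdots=\Theta_{n-1}^2=-2,\qquad C^2=1.
\]
The nodal curve $C$ meets $\Theta$ once, transversally, at a point of $\Theta_0$ where both are smooth. The chain $A$ is disjoint from $C\cup\Theta$.

\begin{proposition}\label{prop:construction}
There are $\Q$-homology $\CP^2$'s $S_n^+$ and $S_n^-$ such that:
\begin{enumerate}
\item the singularities of each are one point of type $(p,q)$ and, if $d=5$, one point of type $(5,4)$;
\item $K_{S_n^+}$ and $-K_{S_n^-}$ are ample, and both have square $n/p$;
\item the minimal resolutions $X_n^\pm$ are rational, and $X_n^-$ has an effective anticanonical divisor.
\end{enumerate}
\end{proposition}

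\begin{proof}
We omit the subscript $n$. Each of $X^\pm$ is a blow-up of $Y$ at three points, so $b_2(X^\pm)=12$ and $K_{X^\pm}^2=-2$.

To obtain $X^+$, blow up the node of $C$, the point $\Theta_0\cap\Theta_{n-1}$, and then the point where the second exceptional curve meets $\Theta_0$. Call the exceptional curves $E_0,E_1,E_2$, in this order. We get the chain
\[
C,\ \Theta_0,\ \Theta_1,\ \dots,\ \Theta_{n-1},\ E_1
\]
of Figure \ref{fig:chains} (a).

To obtain $X^-$, blow up $\Theta_0\cap\Theta_1$, with exceptional curve $G_1$. Then blow up $\Theta_0\cap G_1$, with exceptional curve $G_2$, and finally $G_1\cap G_2$, with exceptional curve $G_3$. We get the chain
\[
G_1,\ \Theta_1,\ \Theta_2,\ \dots,\ \Theta_{n-1},\ \Theta_0,\ G_2
\]
of Figure \ref{fig:chains} (b). All three centers are nodes of an anticanonical cycle, so this chain together with $G_3$ is an anticanonical divisor on $X^-$.

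\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=1.05,
b/.style={circle,fill,inner sep=1.4pt},
w/.style={circle,draw,fill=white,inner sep=1.4pt}]
\node at (-2.4,0) {(a)};
\draw (0,0)--(3.5,0) (4.5,0)--(8,0);
\node at (4,0) {$\cdots$};
\draw (0,0) to[bend left=20] (-1.1,-0.9);
\draw (0,0) to[bend right=20] (-1.1,-0.9);
\draw (1.5,0) to[out=-25,in=180] (4.75,-0.9) to[out=0,in=205] (8,0);
\foreach \x/\l/\s in {0/{C}/-3, 1.5/{\Theta_0}/-3, 3/{\Theta_1}/-2, 5/{\Theta_{n-2}}/-2, 6.5/{\Theta_{n-1}}/-3, 8/{E_1}/-2}
{\node[b] at (\x,0) {}; \node at (\x,0.3) {$\s$}; \node at (\x,0.7) {$\l$};}
\node[w] at (-1.1,-0.9) {}; \node at (-1.1,-1.2) {$E_0$};
\node[w] at (4.75,-0.9) {}; \node at (4.75,-1.2) {$E_2$};
\begin{scope}[shift={(0,-2.7)}]
\node at (-2.4,0) {(b)};
\draw (0,0)--(3.5,0) (4.5,0)--(8,0);
\node at (4,0) {$\cdots$};
\draw (0,0) to[out=-25,in=180] (4,-0.9) to[out=0,in=205] (8,0);
\foreach \x/\l/\s in {0/{G_1}/-3, 1.5/{\Theta_1}/-3, 3/{\Theta_2}/-2, 5/{\Theta_{n-1}}/-2, 6.5/{\Theta_0}/-3, 8/{G_2}/-2}
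{\node[b] at (\x,0) {}; \node at (\x,0.3) {$\s$}; \node at (\x,0.7) {$\l$};}
\node[w] at (4,-0.9) {}; \node at (4,-1.2) {$G_3$};
\end{scope}
\end{tikzpicture}
\caption{Dual graphs on (a) $X^+$ and (b) $X^-$. White vertices are $(-1)$-curves. The chain $A$ is not shown.}
\label{fig:chains}
\end{figure}

In either case, denote the chain by $D_1,\dots,D_{n+2}$, in the order listed. Then $D_j^2=-b_j$, where
\[
(b_1,\dots,b_{n+2})=\left(3,3,[2]^{n-2},3,2\right).
\]
Let $D^\pm$ be the union of this chain and $A$. It has $(n+2)+(d-1)=11$ components. Its contraction $\pi\colon X^\pm\to S^\pm$ is therefore a $\Q$-homology $\CP^2$ satisfying (1) and (3).

Write $\pi^*K_{S^\pm}=K_{X^\pm}+\sum_j a_jD_j$; the $(-2)$-curves of $A$ do not appear. By adjunction, the coefficients are determined by
\[
b_ja_j-a_{j-1}-a_{j+1}=b_j-2,\qquad a_0=a_{n+3}=0.
\]
Substitution shows that the solution is
\[
a_1=\frac{9n+2}{p},\qquad a_j=\frac{12n+6-2j}{p}\quad(2\leq j\leq n+1),\qquad a_{n+2}=\frac{5n+2}{p}.
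\]
Since $K_{X^\pm}\cdot D_j=b_j-2$, we obtain
\[
K_{S^\pm}^2=-2+a_1+a_2+a_{n+1}=\frac np.
\]
The curve $E_0$ meets $D^+$ only in $D_1$, twice. The curve $G_3$ meets $D^-$ once in $D_1$ and once in $D_{n+2}$. Hence
\[
\pi^*K_{S^+}\cdot E_0=-1+2a_1=\frac{3n}{p}>0,\qquad
\pi^*K_{S^-}\cdot G_3=-1+a_1+a_{n+2}=-\frac np<0.
\]
Both surfaces have Picard number one, so (2) follows.
\end{proof}

Let $W_n^\pm\subset X_n^\pm$ be the 4-manifolds associated with these surfaces in Section \ref{subsec:planes}. Then
\[
\partial W_9^\pm=L(139,84)\qquad\text{and}\qquad \partial W_5^\pm=L(79,48)\sqcup L(5,1).
\]
By Lemma \ref{lem:homology}, $H_1(W_n^\pm)=0$, and $H_2(W_n^\pm)$ is generated by a nef class $H^\pm$ with
\begin{equation}\label{eq:numbers}
(H^\pm)^2=pd,\qquad K_{X_n^\pm}\cdot H^\pm=\pm\sqrt{nd}.
\end{equation}
These numbers are $139$ and $\pm3$ for $n=9$, and $395$ and $\pm5$ for $n=5$.

As in \cite{JPP24}, we control the fundamental group by means of a Zariski open subset. Here one subset serves for both surfaces.

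\begin{proposition}\label{prop:pi1}
The manifolds $W_n^+$ and $W_n^-$ are simply-connected.
\end{proposition}

\begin{proof}
Put $U:=R\setminus(\sigma\cup\Theta\cup C\cup A)$. The contraction of $\sigma$ and all the blow-ups take place away from $U$, and $U$ misses $D^\pm$. So $U$ is a Zariski open subset of both smooth loci, and $\pi_1(W_n^\pm)$ is a quotient of $\pi_1(U)$.

The elliptic fibration restricts to a surjection $U\to\C^*$ with reduced fibers. Its general fiber $F$ is a once-punctured torus. By \cite[Lemma 1.5]{Nor83}, the sequence
\[
\pi_1(F)\to\pi_1(U)\to\pi_1(\C^*)\to1
\]
is exact. The node of $C'$ lies in $U$. Its vanishing cycle is a nonseparating simple closed curve on $F$ that is null-homotopic in $U$. Such a curve belongs to a free basis of the rank two free group $\pi_1(F)$, so the image of $\pi_1(F)$ is cyclic.

Therefore $\pi_1(U)$ is solvable, and so is $\pi_1(W_n^\pm)$. A solvable group with trivial abelianization is trivial, and $H_1(W_n^\pm)=0$.
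\end{proof}

\section{Exotic Fillings of Lens Spaces}\label{sec:fillings}
We now compare $W_n^+$ with $W_n^-$. Theorem \ref{thm:filling} is the case $n=9$ of the next two propositions.

\begin{proposition}\label{prop:homeo}
There is a homeomorphism $W_n^+\to W_n^-$ that restricts to a diffeomorphism of the boundary. For $n=9$, this restriction can be taken to be the identity.
\end{proposition}

\begin{proof}
Both manifolds are simply-connected by Proposition \ref{prop:pi1}, and they have $b_2=b_2^+=1$ by \eqref{eq:numbers}. The numbers $139$, $79$ and $5$ are odd primes, so Corollary \ref{cor:homeo} applies.
\end{proof}

\begin{proposition}\label{prop:genus}
Put $g^\pm:=1+\frac12\left(pd\pm\sqrt{nd}\right)$. Thus $(g^-,g^+)$ is $(69,72)$ for $n=9$ and $(196,201)$ for $n=5$. A generator of $H_2(W_n^-)$ is represented by a smoothly embedded connected surface of genus $g^-$. For any homotopy $4$-sphere $Z$, no such surface of genus less than $g^+$ represents a generator of $H_2(W_n^+\#Z)$.

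Consequently, the interiors of $W_n^+\#Z$ and $W_n^-\#Z'$ are not diffeomorphic for any homotopy $4$-spheres $Z$ and $Z'$.
\end{proposition}

\begin{proof}
The surface $X_n^-$ has an effective anticanonical divisor, and $-K_{X_n^-}\cdot H^-\geq3$ by \eqref{eq:numbers}. By Theorem \ref{thm:harbourne}, the system $|H^-|$ has no base points. A general member $\Sigma$ is smooth by Bertini's theorem, and it is connected because $H^-$ is nef with positive square. It contains no component of $D^-$ and has intersection number zero with each of them. Hence it lies in $X_n^-\setminus D^-$, which is diffeomorphic to the interior of $W_n^-$. By the adjunction formula and \eqref{eq:numbers}, $\Sigma$ has genus $g^-$.

Now let $\Sigma'$ be a connected surface representing a generator of $H_2(W_n^+\#Z)$. With a suitable orientation, it represents $H^+$ in $X_n^+\#Z$. Theorem \ref{thm:adjunction} and \eqref{eq:numbers} show that its genus is at least $g^+$.

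Finally, $\Sigma$ persists in the interior of $W_n^-\#Z'$. A diffeomorphism of the interiors would carry it to a surface of genus $g^-<g^+$ representing a generator of $H_2(W_n^+\#Z)$, which is impossible.
\end{proof}

The closed manifolds $X_9^+$ and $X_9^-$ are rational surfaces with $b_2=12$, so they are diffeomorphic. The exotic behavior thus lies in the position of the chains.

\begin{corollary}
The manifold $\CP^2\#11\overline{\CP}{}^2$ contains two linear chains of smoothly embedded spheres, both of type $\left[3,3,[2]^7,3,2\right]$, that are related by an ambient homeomorphism but by no ambient diffeomorphism.
\end{corollary}

\begin{proof}
The regular neighborhoods of $D^+$ and $D^-$ are the same plumbing, and Proposition \ref{prop:homeo} extends this identification over the complements. A diffeomorphism carrying $D^+$ to $D^-$ would contradict Proposition \ref{prop:genus}.
\end{proof}

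\section{Exotic Circle Actions on the 5-Sphere}\label{sec:actions}
The passage from 4-manifolds to circle actions is standard \cite{FS85,Kol08}. We go through it in order to carry the homeomorphism along.

\begin{proof}[Proof of Theorem \ref{thm:action}]
Fix $n\in\{9,5\}$ and write $W^\pm$ for $W_n^\pm$. Let $f\colon W^+\to W^-$ be the homeomorphism of Proposition \ref{prop:homeo}, and use it to identify the boundaries smoothly. Choose a generator $e^-$ of $H^2(W^-)\cong\Z$, and put $e^+:=f^*e^-$. Let $P^\pm\to W^\pm$ be the smooth principal circle bundle with Euler class $e^\pm$.

Since $H^3(W^\pm,\partial W^\pm)\cong H_1(W^\pm)=0$, the class $e^\pm$ restricts to a generator of $H^2(L)$ for each boundary component $L=S^3/\Z_m$. This generator is the same for both signs, and it corresponds to a faithful character $\Z_m\to S^1$. Thus $P^\pm|_L$ is isomorphic to the boundary of
\[
N_L:=(B^4\times S^1)/\Z_m,
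\]
where $\Z_m$ acts on $S^1$ through this character. The space $N_L$ is a smooth manifold. The circle acts freely on it except along the central orbit, whose isotropy group is $\Z_m$. Gluing all the $N_L$ to $P^\pm$ gives a closed 5-manifold $M^\pm$ with a smooth pseudofree action. The isotropy groups of the exceptional orbits are $\Z_{139}$ for $n=9$, and $\Z_{79}$ and $\Z_5$ for $n=5$.

We first identify $M^\pm$. The connecting map $\pi_2(W^\pm)\to\pi_1(S^1)$ is evaluation of $e^\pm$, which is an isomorphism. Hence $P^\pm$ is 2-connected. The exceptional orbits have codimension four and their complement retracts onto $P^\pm$, so $M^\pm$ is 2-connected as well. By Smale's classification \cite{Sma62}, it is diffeomorphic to $S^5$.

Next, $f$ lifts to an equivariant homeomorphism $P^+\to P^-$, because $f^*e^-=e^+$. Over the boundary, both bundles have been identified with $\bigsqcup_L\partial N_L$, and the lift is multiplication by a continuous map $\partial W^+\to S^1$. This map is null-homotopic, since $H^1(\partial W^+)=0$, so it extends over $W^+$. Dividing by an extension, we obtain a lift that is the identity over the boundary. It extends by the identity over each $N_L$ to an equivariant homeomorphism $M^+\to M^-$.

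Finally, the quotient of the free part of $M^\pm$ is diffeomorphic to the interior of $W^\pm$. An equivariant diffeomorphism $M^+\to M^-$ would induce a diffeomorphism of these interiors, contrary to Proposition \ref{prop:genus}. The same holds if we allow an automorphism of the circle.
\end{proof}

\section{Discussion of Hwang--Keum's and Kojima's Examples}\label{sec:discussion}
Hwang and Keum \cite[Theorem 1.5]{HK12} constructed a family of rational $\Q$-homology $\CP^2$'s with one cyclic singularity, of order $27b^2-36b+4$, and with ample canonical divisor for $b\geq3$. The order is $139$ for $b=3$, and we regard $S_9^+$ as that member of their family. Joining blown-up singular fibers along a section is also familiar from the work of Lee and Park \cite{LP07}. Rank one log del Pezzo surfaces with a single singular point were classified by Kojima \cite{Koj99}, and $S_9^-$ is such a surface.

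The coincidence of singularities has a simple explanation. Close up the chain $\left[3,3,[2]^7,3,2\right]$ with a $(-1)$-vertex and blow down three times. The result is the cycle with one $(-1)$-vertex and eight $(-2)$-vertices, which is the anticanonical cycle of $Y$. Reversing these blow-downs produces $X_9^-$.

Our method has two limitations. First, the singularities of a $\Q$-homology $\CP^2$ determine $K_S^2$, so only the sign of $K_X\cdot H$ is available to distinguish two of them. In particular, we do not decide whether the fillings compared in \cite{JPP24} are diffeomorphic, since the planes constructed there have anti-ample canonical divisor. Second, we have not found an infinite family of coincidences.

\begin{question}
Do infinitely many lens spaces bound an exotic simply-connected pair with $b_2=1$? Does any lens space bound infinitely many smooth structures on one such manifold?
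\end{question}

Since $139/84=[2,3,10,3]$, each of $W_9^\pm$ can be capped off with a positive definite plumbing of four spheres. The result is closed, simply-connected and definite, hence homeomorphic to $\#5\CP^2$ by the theorems of Donaldson and Freedman. Theorem \ref{thm:adjunction} says nothing about these manifolds.

\begin{question}
Is the closed manifold obtained in this way from $W_9^+$ diffeomorphic to $\#5\CP^2$?
\end{question}

\end{document}
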